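# The optimal error in intrinsic freeness, and exact separation for all Gaussian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bandeira, Boedihardjo and van Handel asked whether every $d\times d$ Gaussian random matrix satisfies $\mathbf E\|X\|\le\|X_{\rm free}\|+Cv(X)\sqrt{\log d}$. We prove that it does. We also show that, once $v(X)\sqrt{\log d}\ll\sigma(X)$, every ordered eigenvalue of a self-adjoint Gaussian matrix is close to the corresponding quantile of $X_{\rm free}$. This gives an exact separation theorem, of the kind proved by Loubaton and Vallet for the information-plus-noise model, for arbitrary mean and covariance.

## 1. Introduction

Let $A_0,\dots,A_n$ be Hermitian $d\times d$ matrices, let $g_i$ be independent standard real Gaussians, and let $s_i$ be a free semicircular family in a $C^*$-algebra with faithful trace $\tau$. Put
$$X=A_0+\sum_{i=1}^n g_iA_i,\qquad X_{\rm free}=A_0\otimes1+\sum_{i=1}^nA_i\otimes s_i,\qquad S(B)=\sum_{i=1}^nA_iBA_i .$$
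Every Hermitian matrix with jointly Gaussian entries has this form. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and define
$$\sigma^2=\|S(I)\|,\qquad v^2=\sup_{\|B\|_2\le1}\sum_{i\ge1}|\operatorname{Tr}A_iB|^2=\sup_{c\in\mathbb C^n,\,|c|\le1}\Big\|\sum_{i\ge1} c_iA_i\Big\|_2^2 .$$
Thus $v^2$ is the norm of the covariance matrix of the entries of $X$. We assume $v>0$. Let $\sigma_*\le v$ be the Lipschitz constant of $g\mapsto X$ in operator norm. Throughout, $C$ and $\lesssim$ refer to universal constants.

### Previous results

Bandeira, Boedihardjo and van Handel [3], building on [10, 14], proved the *intrinsic freeness* inequality
$$\mathbf E\|X\|\le\|X_{\rm free}\|+C\sigma^{1/2}v^{1/2}(\log d)^{3/4}.$$
They asked whether the error can be replaced by $Cv\sqrt{\log d}$.

The best result I know is due to Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [5, Theorem 1.6] (October 2026). For centered $X$ they prove
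$$\mathbf E\|X\|\le\|X_{\rm free}\|+Cv\sqrt{\log d}+C\sigma^{1/3}v^{2/3}(\log d)^{1/3}.\tag{1}$$
They restate the question and describe (1) as a partial answer. The last term dominates the error throughout the free regime $v\sqrt{\log d}\ll\sigma$.

For the whole spectrum, Bandeira, Cipolloni, Schröder and van Handel [4, Theorem 2.2] bound the Hausdorff distance between $\operatorname{sp}(X)$ and $\operatorname{sp}(X_{\rm free})$ by $C\sigma^{1/2}v^{1/2}(\log d)^{3/4}$, with subgaussian tails. This does not count eigenvalues. Exact counts are known for particular models, for example [2, 6, 13], and under mean-field assumptions [1b].

### New results

**Theorem 1.** We have
$$\mathbf E\lambda_{\max}(X)\le\lambda_{\max}(X_{\rm free})+2v+2v\sqrt{2\log d}.$$
For any $d_1\times d_2$ Gaussian matrix, with $X_{\rm free}$ defined as above and $v=\sup_{|c|\le 1}\|\sum c_iA_i\|_2$,
$$\mathbf E\|X\|\le\|X_{\rm free}\|+8v\sqrt{\log(d_1+d_2)}.$$

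This answers the question of [3], with arbitrary mean. For a diagonal matrix with independent standard Gaussian entries, $v=1$, $\lambda_{\max}(X_{\rm free})=2$ and $\mathbf E\lambda_{\max}(X)\sim\sqrt{2\log d}$. So the first bound is asymptotically optimal up to a factor $2$ in the error.

Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $X$, and let $\mu$ be the spectral distribution of $X_{\rm free}$. Define
$$\mathcal N(a)=d\cdot\mu((a,\infty)),\qquad\gamma(u)=\inf\{a:\mathcal N(a)\le u\},\qquad \mathcal W=\max_{k\le d}\ \sup_{k-1<u<k}|\lambda_k-\gamma(u)| .$$
Thus $\mathcal W$ is the $\infty$-Wasserstein distance between $\mu$ and the empirical spectral distribution of $X$. With $L=\log(2d)$, set
$$\varepsilon=v\sqrt L+\min\big\{\sigma^{1/3}v^{2/3}L^{1/3},\ \sigma^{1/5}v^{4/5}L^{3/5}\big\}.$$

**Theorem 2.** We have $\mathbf E\mathcal W\le C\varepsilon$, and $\mathbf P(\mathcal W>C\varepsilon+\sigma_*t)\le e^{-t^2/2}$ for all $t\ge0$.

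**Corollary 3 (exact separation).** Suppose $\operatorname{dist}(a,\operatorname{sp}X_{\rm free})>C\varepsilon+\sigma_*t$, and let $M_a=(\mathrm{id}\otimes\tau)[(X_{\rm free}-a)^{-1}]$. With probability at least $1-e^{-t^2/2}$, the matrix $X$ has exactly $\mathcal N(a)$ eigenvalues above $a$. This number equals the number of positive eigenvalues of $A_0-a-S(M_a)$.

The distance $\mathcal W$ dominates the Hausdorff distance between the spectra and also records multiplicities. Theorem 2 gives an error $o(\sigma)$ when $v/\sigma=o(L^{-1/2})$, whereas [4] needs $v/\sigma=o(L^{-3/2})$.

The exponent $1/2$ in this condition cannot be lowered. A direct sum of independent normalized GUE matrices of equal size has $\sigma=1$ and free edge $2$, while its largest diagonal entry is about $v\sqrt{2\log d}$. I do not claim that the rate $\varepsilon$ is optimal. Whether $\mathbf E\mathcal W\lesssim v\sqrt L$ always holds is left open.

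### Method and credit

Loubaton and Vallet [13] combine two ideas. The first has a parallel in our proof of Theorem 1, and the plan for Theorem 2 comes from the second.

First, they work in the subordination variable, in which the spectral edges are extrema of an explicit function. Lehner's formula is the matrix form of this description. For Theorem 1 we let the subordination variable absorb each Gaussian increment. What remains has size $v$ rather than $\sigma$.

Second, following [9, 10], they compute the trace of a smooth step function with error less than one, and then use that eigenvalue counts are integers. For Theorem 2 we do the same, but allow the step to move. No spectral gap is then needed.

Interpolation between Gaussian and free models is used in [3, 7, 15]. A Lehner potential with a Tsallis regularizer is used for discrepancy problems in [11]. Moving the spectral parameter with the noise is related to the random characteristics of [8].

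## 2. A crossing inequality

The next lemma is a weighted form of the bound on Tropp's alignment parameter in [3]. Compare also [5, Proposition 1.3].

**Lemma 4.** For all $d\times d$ matrices $U,V,W$,
$$\sum_{i\ge1}\|S(WA_iV)U\|_2^2\le v^4\|W\|^2\sum_{j\ge1}\|VA_jU\|_2^2 .$$

*Proof.* The $(a,c)$ entry of $S(WA_iV)U$ is $\operatorname{Tr}(A_iT_{ac}W)$, where $T_{ac}=\sum_jVA_jUe_ce_a^*A_j$. By the first formula for $v$, the left side is at most $v^2\|W\|^2\sum_{a,c}\|T_{ac}\|_2^2$. Since $(T_{ac})_{be}=\sum_j(VA_jU)_{bc}(A_j)_{ae}$, the second formula gives
$$\sum_{a,c}\|T_{ac}\|_2^2=\sum_{b,c}\Big\|\sum_j(VA_jU)_{bc}A_j\Big\|_2^2\le v^2\sum_j\|VA_jU\|_2^2.\qquad\square$$

## 3. Proof of Theorem 1

We use Lehner's formula ([12, Corollary 1.5], in the form stated in [4, §1.2]). For any Hermitian coefficients,
$$\lambda_{\max}(X_{\rm free})=\inf_{Z\succ0}\lambda_{\max}\big(A_0+Z^{-1}+S(Z)\big).\tag{2}$$

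Fix $\theta>0$. For Hermitian $K$ let $F(K)=\theta^{-1}\log\operatorname{Tr}e^{\theta K}$ and $\rho=e^{\theta K}/\operatorname{Tr}e^{\theta K}$. Then $\lambda_{\max}(K)\le F(K)\le\lambda_{\max}(K)+\theta^{-1}\log d$, and
$$DF(K)[B]=\operatorname{Tr}\rho B,\qquad 0\le D^2F(K)[B,B]\le\theta\operatorname{Tr}\rho B^2.\tag{3}$$
Indeed, $F$ is convex and
$$D^2F(K)[B,B]=\theta\int_0^1\operatorname{Tr}(\rho^\alpha B\rho^{1-\alpha}B)\,d\alpha-\theta(\operatorname{Tr}\rho B)^2.$$
The upper bound follows from the weighted arithmetic–geometric mean inequality in an eigenbasis of $\rho$.

**Step 1: the potential.** Let $T(B)=S(B)+v^2B$. This map is self-adjoint for the trace pairing. For Hermitian $A$ and $s>0$, define
$$\Psi(A,s)=\min_{Z\succ0}F\big(A+Z^{-1}+sT(Z)\big).$$
The objective is at least $\lambda_{\min}(A)+\lambda_{\max}(Z^{-1}+sv^2Z)$, so the minimum is attained. The second derivative of the objective in $Z$, in a direction $B\ne0$, is at least $2\operatorname{Tr}(\rho Z^{-1}BZ^{-1}BZ^{-1})>0$. Hence the minimizer is unique, and it is smooth in $(A,s)$ by the implicit function theorem. The objective is jointly convex in $(A,Z)$, so $\Psi$ is convex in $A$.

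From now on $Z$ is the minimizer, $K=A+Z^{-1}+sT(Z)$, and $\rho$ is the associated density matrix. Stationarity in $Z$ reads
$$\rho=sZT(\rho)Z=sZS(\rho)Z+sv^2Z\rho Z.\tag{4}$$
It follows that
$$\operatorname{Tr}ZS(\rho)Z\le\frac1s,\qquad sv^2Z\rho Z\preceq\rho,\qquad\|Z\|^2\le\frac1{sv^2}.\tag{5}$$
For the third inequality, test the second on a top eigenvector of $Z$ and use $\rho\succ0$. Stationarity also gives
$$\nabla_A\Psi=\rho,\qquad\partial_s\Psi=\operatorname{Tr}\rho T(Z)\ge\operatorname{Tr}\rho S(Z).\tag{6}$$

**Step 2: absorbing an increment.** Fix $i\ge1$. For small real $h$, use the trial point
$$Z_h=(Z^{-1}-hA_i)^{-1}=Z+hZA_iZ+h^2ZA_iZA_iZ+O(h^3).$$
It cancels the increment $hA_i$ exactly, so
$$\Psi(A+hA_i,s)\le F\big(K+sT(Z_h-Z)\big).$$
Equality holds at $h=0$, so the second derivatives at $0$ satisfy the same inequality. Put $\Delta_i=sT(ZA_iZ)$. By (3) and then (4),
$$\begin{aligned}D_A^2\Psi[A_i,A_i]&\le2s\operatorname{Tr}\rho\,T(ZA_iZA_iZ)+\theta\operatorname{Tr}\rho\Delta_i^2\\&=2\operatorname{Tr}\rho A_iZA_i+\theta\|\Delta_i\rho^{1/2}\|_2^2.\end{aligned}\tag{7}$$

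**Step 3: the remainder.** Write $\Delta_i=sS(ZA_iZ)+sv^2ZA_iZ$. By Lemma 4 and (5),
$$\sum_i\|sS(ZA_iZ)\rho^{1/2}\|_2^2\le s^2v^4\|Z\|^2\operatorname{Tr}ZS(\rho)Z\le v^2 .$$
By (5) again,
$$\sum_i\|sv^2ZA_iZ\rho^{1/2}\|_2^2=s^2v^4\operatorname{Tr}ZS(Z\rho Z)Z\le sv^2\operatorname{Tr}ZS(\rho)Z\le v^2 .$$
Hence $\sum_i\|\Delta_i\rho^{1/2}\|_2^2\le4v^2$. Summing (7) and subtracting (6), we obtain
$$\frac12\sum_iD_A^2\Psi[A_i,A_i]-\partial_s\Psi\le2\theta v^2.\tag{8}$$

**Step 4: interpolation.** Let $G=\sum_ig_iA_i$ and $\varphi(t)=\mathbf E\Psi(A_0+\sqrt t\,G,1-t)$ for $0\le t<1$. By (5)–(7) and convexity, $\nabla_A\Psi$ and the derivatives in (8) are bounded uniformly in $A$, locally uniformly in $s>0$. So $\varphi$ is continuous, and Gaussian integration by parts gives $\varphi'\le2\theta v^2$ on $(0,1)$. Since $\Psi(A,s)\ge\lambda_{\max}(A)$, letting $t\uparrow1$ gives
$$\mathbf E\lambda_{\max}(X)\le\Psi(A_0,1)+2\theta v^2 .$$
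Let $s_0$ be a further free semicircular element, so that $\|s_0\|=2$. Apply (2) to $X_{\rm free}+vI\otimes s_0$, whose covariance map is $T$. This gives
$$\Psi(A_0,1)\le\lambda_{\max}(X_{\rm free})+2v+\theta^{-1}\log d .$$
Optimizing over $\theta$ proves the first claim.

For the second claim, apply the first to $\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$. Its top eigenvalue is $\|X\|$, its free edge is $\|X_{\rm free}\|$, and its parameter $v$ is at most $\sqrt2$ times that of $X$. Finally, $2\sqrt2+4\sqrt{\log(d_1+d_2)}\le8\sqrt{\log(d_1+d_2)}$. $\square$

## 4. Resolvent estimates

We turn to Theorem 2. Everything in this section is deterministic.

### 4.1 Identities

Let $Y=A\otimes1+\sum_{j=0}^nB_j\otimes s_j$ have Hermitian coefficients, with $B_0=\kappa I$ for some $\kappa\ge0$. Put $\Phi(U)=\sum_{j\ge0}B_jUB_j$ and $\hat\sigma^2=\|\Phi(I)\|$. We identify $U$ with $U\otimes1$ and write $\tau$ for $\mathrm{id}\otimes\tau$. For nonreal $z$ let
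$$R(z)=(Y-z)^{-1},\quad M_z=\tau[R(z)],\quad P_z=|\operatorname{Im}M_z|\succ0,\quad H_z=|\operatorname{Im}z|+\Phi(P_z).$$
Note that $M_{\bar z}=M_z^*$ and that $\operatorname{Im}M_z$ is definite, with the sign of $\operatorname{Im}z$.

The noncrossing Wick formula gives the free integration by parts rule
$$\tau[(B_j\otimes s_j)U_0YU_1\cdots YU_k]=\sum_{l=1}^kB_j\,\tau[U_0Y\cdots YU_{l-1}]\,B_j\,\tau[U_lY\cdots YU_k].\tag{9}$$
Apply it to the Neumann series of $R(z)$ and of $R(w)UR(z)$, and continue analytically. With $\Gamma=\tau[R(w)UR(z)]$, we get the Dyson equation and its linearization:
$$M_z^{-1}=A-z-\Phi(M_z),\qquad M_w^{-1}\Gamma M_z^{-1}-\Phi(\Gamma)=U.\tag{10}$$
The second identity gives a left inverse of the linear map $U\mapsto\Gamma$. In finite dimension it is also a right inverse, so
$$\tau\big[R(w)\big(U-\Phi(M_wUM_z)\big)R(z)\big]=M_wUM_z.\tag{11}$$
Taking imaginary parts in the Dyson equation gives
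$$P_z=M_zH_zM_z^*=M_z^*H_zM_z.\tag{12}$$
We also have
$$\|P_z\|\le\|M_z\|\le1/\max(|\operatorname{Im}z|,\kappa).\tag{13}$$
Only the bound by $1/\kappa$ needs proof. Take unit vectors $x,y$ with $M_zx=\|M_z\|y$ and $M_z^*y=\|M_z\|x$. Then $\langle x,M_zx\rangle=\langle y,M_zy\rangle$, so $\langle x,P_zx\rangle=\langle y,P_zy\rangle>0$. Now test $P_z\succeq\kappa^2M_z^*P_zM_z$ on $x$.

### 4.2 Comparing two spectral parameters

Fix nonreal $z,w$ and abbreviate
$$P=P_z,\quad Q=P_w,\quad H=H_w,\quad\omega=|\operatorname{Im}w|,\quad m=\operatorname{Tr}P,\quad\ell=1+|w-z|/\omega .$$
Write $\|U\|_P=\|UP^{1/2}\|_2$. For a tuple of matrices write $\|(U_j)\|_P^2=\sum_j\|U_j\|_P^2$. By (12), $M_z\Phi(P)M_z^*\preceq P$, so
$$\|(UM_zB_j)\|_P\le\|U\|_P\quad\text{for all }U.\tag{14}$$

The next bounds involve only $m=\operatorname{Tr}P_z$ and are uniform as $\operatorname{Im}z\to0$. This keeps distant parts of the spectrum from affecting the count at a given point.

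**Lemma 5.**

(a) $\operatorname{Tr}P\Phi(Q)\le19\,\hat\sigma\ell^2m$.

(b) $\kappa^2\|(M_wB_jM_z)\|_P^2\le18\,\ell^2m$.

*Proof.* Put
$$u=w-z,\quad N=M_w-M_z,\quad\Xi=H^{-1}(u+\Phi(N)),\quad D_j=NB_j-QB_j\Xi .$$
By (10), $N=M_wH\Xi M_z$. By (12), $M_w^*Q^{-1}M_w=H^{-1}$. Therefore
$$W:=N^*Q^{-1}N=M_z^*\Xi^*H\Xi M_z,\qquad M_w^*Q^{-1}N=\Xi M_z.\tag{15}$$
Expanding with $\Phi(N)=H\Xi-u$ and $\Phi(Q)=H-\omega$ gives
$$\mathcal E:=\sum_jD_j^*Q^{-1}D_j+\omega\Big(\Xi-\frac u\omega\Big)^*\Big(\Xi-\frac u\omega\Big)=\Phi(W)-\Xi^*H\Xi+\frac{|u|^2}\omega.\tag{16}$$
By (14) with $U=H^{1/2}\Xi$, we have $\operatorname{Tr}P\Phi(W)\le\operatorname{Tr}P\Xi^*H\Xi$. Hence $\operatorname{Tr}P\mathcal E\le\ell^2\omega m$. The terms defining $\mathcal E$ are positive semidefinite, so
$$\|(Q^{-1/2}D_j)\|_P\le\ell\sqrt{\omega m},\qquad\|\Xi\|_P\le2\ell\sqrt m.\tag{17}$$

(a) Let $c=\pm2i$ be such that $M_w-M_w^*=cQ$. Put $\Xi_1=\Xi/c$ and $\Xi_2=I-\Xi_1$. Then $\|\Xi_1\|_P\le\ell\sqrt m$ and $\|\Xi_2\|_P\le2\ell\sqrt m$. From (15) and the definition of $D_j$,
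$$M_w^*B_j\Xi=\Xi M_zB_j-M_w^*Q^{-1}D_j,\qquad M_wB_j\Xi_2=M_zB_j+D_j-M_w^*B_j\Xi_1 .$$
Both $\|M_w^*Q^{-1/2}\|$ and $\|Q^{1/2}\|$ are at most $\omega^{-1/2}$. So (14) and (17) give
$$\|(M_w^*B_j\Xi_1)\|_P\le\tfrac32\ell\sqrt m,\qquad\|(M_wB_j\Xi_2)\|_P\le4\ell\sqrt m .$$
For any $U$, Cauchy–Schwarz gives
$$\begin{aligned}\|(Q^{1/2}B_jU)\|_P^2&=\Big|\operatorname{Im}\sum_j\operatorname{Tr}PU^*B_jM_wB_jU\Big|\\&\le\hat\sigma\|U\|_P\min\big\{\|(M_wB_jU)\|_P,\ \|(M_w^*B_jU)\|_P\big\}.\end{aligned}$$
Apply this to $\Xi_1$ and $\Xi_2$, whose sum is $I$. We obtain
$$\operatorname{Tr}P\Phi(Q)=\|(Q^{1/2}B_j)\|_P^2\le2(\tfrac32+8)\hat\sigma\ell^2m.$$

(b) Let $P'=\kappa^2M_zPM_z^*\preceq P$ and $q=\|Q\|$. The quantity to be bounded is $\|(M_wB_j)\|_{P'}^2$. By (16) and (15),
$$\operatorname{Tr}P'\Phi(W)\le\operatorname{Tr}P'\mathcal E+\operatorname{Tr}P'\Xi^*H\Xi\le\ell^2\omega m+\kappa^2\|Q^{-1/2}N\|_P^2 .$$
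Since $\kappa N=D_0+\kappa Q\Xi$, (17) gives $\kappa\|Q^{-1/2}N\|_P\le\ell\sqrt m\,(\sqrt\omega+2\kappa\sqrt q)$. By (13), $q\omega\le1$ and $q\kappa\le1$. Hence
$$\|(NB_j)\|_{P'}^2\le q\operatorname{Tr}P'\Phi(W)\le10\,\ell^2m .$$
Finally, $\|(M_zB_j)\|_{P'}^2\le m$ by (14), and $(1+\sqrt{10})^2\le18$. $\square$

### 4.3 A classical increment against a free increment

Fix $\eta\ge0$ and $0<s\le1$, and specialize to
$$Y=A+\sqrt s\Big(\eta I\otimes s_0+\sum_{i\ge1}A_i\otimes s_i\Big).\tag{18}$$
Then $\kappa=\eta\sqrt s$, $\Phi=s(S+\eta^2\mathrm{id})$ and $\hat\sigma\le\sqrt s(\sigma+\eta)$.

Define a symmetric, compactly supported signed measure $\nu$ on $\mathbb R^2$ by
$$\iint\phi(x)\psi(y)\,d\nu=\sum_{i\ge1}\Big(\operatorname{Tr}\tau[\phi(Y)A_i\psi(Y)A_i]-\operatorname{Tr}\big(\tau[\phi(Y)]A_i\tau[\psi(Y)]A_i\big)\Big).$$
It is a difference of two positive measures, each of mass at most $d\sigma^2$. Put
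$$\delta(\omega)=\eta+\frac{v^2}{\max(\omega,\eta)},\qquad b(\omega)=\delta(\omega)\sqrt{\frac{\sigma+\eta}\omega}+\frac{\delta(\omega)^2}\omega+\eta .$$

**Proposition 6.** For $\operatorname{Im}z>0$ and nonreal $w$, the quantity
$$J=\iint\operatorname{Im}\Big(\frac1{x-z}\Big)\frac1{y-w}\,d\nu(x,y)$$
satisfies $|J|\lesssim s^{-1/2}\,b(\omega)\,\ell^2m$.

*Proof.* Let $\mathcal P=\operatorname{Im}R(z)\succeq0$, so that $\tau[\mathcal P]=P$. Define $\beta(U,V)=\operatorname{Tr}\tau[\mathcal PV^*R(w)U]$. Then
$$J=\sum_i\beta(A_i,A_i)-\operatorname{Tr}PS(M_w).$$
Put $\Delta_i=\Phi(M_wA_iM_z)$ and $\Delta_i'=\Phi(M_{\bar w}A_iM_z)$. Write $2i\mathcal P=R(z)-R(\bar z)$ and apply (11) to each term:
$$2i\,\beta(A_i-\Delta_i,A_i-\Delta_i')=\operatorname{Tr}\big[(A_i-\Delta_i')^*M_wA_iM_z\big]-\operatorname{Tr}\big[M_{\bar z}A_iM_w(A_i-\Delta_i)\big].$$
The terms containing $\Delta_i'$ and $\Delta_i$ cancel, because $\Phi$ is self-adjoint for the trace pairing. What remains is $2i\operatorname{Tr}PA_iM_wA_i$. Hence
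$$J=\sum_i\big(\beta(\Delta_i,A_i)+\beta(A_i,\Delta_i')-\beta(\Delta_i,\Delta_i')\big).\tag{19}$$

Write $\Delta_i=sS(M_wA_iM_z)+s\eta^2M_wA_iM_z$. Bound the first part by Lemma 4 and (14), and the second by Lemma 5(b). Using (13),
$$\|(\Delta_i)\|_P\le\big(\sqrt s\,v^2\|M_w\|+\sqrt{18}\,\eta\ell\big)\sqrt m\le D:=5\delta(\omega)\ell\sqrt m .$$
The same bound holds for $(\Delta_i')$.

Let $\alpha^2=\sum_i\operatorname{Tr}\tau[\mathcal PA_iR(w)^*R(w)A_i]$. Since $R(w)$ is normal with norm at most $1/\omega$, Cauchy–Schwarz in (19) gives
$$|J|\le2\alpha D+D^2/\omega.$$
On the other hand,
$$\omega\alpha^2=\Big|\operatorname{Im}\sum_i\beta(A_i,A_i)\Big|\le\operatorname{Tr}PS(Q)+|J| .$$
Combine these using $2D\sqrt{|J|/\omega}\le|J|/2+2D^2/\omega$. The result is
$$|J|\le4D\sqrt{\operatorname{Tr}PS(Q)/\omega}+6D^2/\omega .$$
Lemma 5(a) gives $\operatorname{Tr}PS(Q)\le19s^{-1/2}(\sigma+\eta)\ell^2m$, which finishes the proof. $\square$

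We need the limit of this estimate on the real axis. Let $\phi$ be bounded and continuous, and let $\zeta$ be nonreal. Take $z=a+i\epsilon$ and $w=a+\zeta$, integrate against $\phi(a)\,da/\pi$, and let $\epsilon\downarrow0$. Since the Poisson kernel is an approximate identity,
$$\Big|\iint\frac{\phi(x)}{y-x-\zeta}\,d\nu\Big|\lesssim s^{-1/2}\,b(|\operatorname{Im}\zeta|)\,\frac{|\zeta|^2}{|\operatorname{Im}\zeta|^2}\,\operatorname{Tr}\tau[|\phi|(Y)].\tag{20}$$

## 5. The smoothed counting function moves slowly

Fix $\theta>0$. We use the smooth step
$$f(x)=\frac2\pi\arctan e^{\theta x},\qquad f'(x)=\frac\theta\pi\operatorname{sech}\theta x .$$

**Lemma 7.** For $Y$ as in (18),
$$\Big|\iint\frac{f'(x)-f'(y)}{x-y}\,d\nu\Big|\lesssim s^{-1/2}\,b(1/\theta)\operatorname{Tr}\tau[f'(Y)].$$

*Proof.* First take $\theta=1$. Then
$$\frac{f'(x)-f'(y)}{x-y}=(f'(x)+f'(y))\,h(x,y),\qquad h(x,y)=-\frac{\tanh\frac{x+y}2\,\tanh\frac{x-y}2}{x-y}.$$
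The function $h$ is symmetric. Let $\chi(u)=4/((1+u^2)(4+u^2))$. Splitting the left side with the weights $1-\chi(x-y)$ and $\chi(x-y)$ gives
$$\frac{f'(x)-f'(y)}{x-y}=f'(x)k(x,y)+f'(y)k(y,x),\tag{21}$$
where
$$k(x,y)=\frac{1-\chi(x-y)}{x-y}+h(x,y)\chi(x-y).$$

Since
$$\frac{1-\chi(u)}u=\frac43\,\frac u{1+u^2}-\frac13\,\frac u{4+u^2},$$
the first term of $k$ is a linear combination of $(y-x-\zeta)^{-1}$ with $\zeta\in\{\pm i,\pm2i\}$.

For real $x$, the function $\zeta\mapsto h(x,x+\zeta)\chi(\zeta)$ is analytic near the strip $|\operatorname{Im}\zeta|\le\frac12$. On the strip it is bounded by $C(1+|\zeta|)^{-4}$, uniformly in $x$. Apply Cauchy's formula on the boundary of the strip. Altogether,
$$k(x,y)=\int\frac{c(x,\zeta)}{y-x-\zeta}\,\Lambda(d\zeta).$$
Here $|c|\le1$, $c$ is continuous in $x$, and $\Lambda$ is a fixed positive measure on $\{\frac12\le|\operatorname{Im}\zeta|\le2\}$ with $\int|\zeta|^2d\Lambda<\infty$.

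For general $\theta$, (21) holds with the kernel
$$\theta k(\theta x,\theta y)=\int \frac{c(\theta x,\zeta)}{y-x-\zeta/\theta}\,\Lambda(d\zeta).$$
Use the symmetry of $\nu$, and apply (20) with $\phi(x)=f'(x)c(\theta x,\zeta)$ and with $\zeta/\theta$ in place of $\zeta$. The claim follows because $b(\omega)\lesssim b(1/\theta)$ for $\frac1{2\theta}\le\omega\le\frac2\theta$. $\square$

For $0\le t\le1$, let $Y_t$ be the operator (18) with $A=A_0+\sqrt t\,G$ and $s=1-t$. Thus $Y_0=X_{\rm free}+\eta I\otimes s_0$ and $Y_1=X$. Put
$$F_t(a)=\mathbf E\operatorname{Tr}\tau[f(Y_t-a)].$$

**Proposition 8.** With $b=b(1/\theta)$, we have $F_1(a+Cb)\le F_0(a)\le F_1(a-Cb)$ for all real $a$.

*Proof.* Regard $\Theta=\operatorname{Tr}\tau[f(Y)]$ as a function of $(A,s)$. Then
$$\frac12\sum_iD_A^2\Theta[A_i,A_i]-\partial_s\Theta=\frac12\iint\frac{f'(x)-f'(y)}{x-y}\,d\nu-\frac\eta{2\sqrt s}\operatorname{Tr}\tau[(I\otimes s_0)f'(Y)].$$
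For a polynomial in place of $f$, this follows by differentiating and applying (9) with $j\ge1$. It extends to $f$ by $C^2$ approximation on compact intervals.

Since $f'\ge0$, the last term is at most $\eta s^{-1/2}\operatorname{Tr}\tau[f'(Y)]$ in absolute value. The derivatives of $\Theta$ used here are bounded uniformly in $A$, locally uniformly in $s>0$. Gaussian integration by parts and Lemma 7, applied with $A-a$ in place of $A$, therefore give
$$|\partial_tF_t(a)|\le Cb\,(1-t)^{-1/2}\,\big(-\partial_aF_t(a)\big),\qquad0<t<1 .$$
Let $c(t)=Cb\int_0^t(1-t')^{-1/2}dt'\le2Cb$. Then $F_t(a+c(t))$ is nonincreasing in $t$, and $F_t(a-c(t))$ is nondecreasing. Both are continuous on $[0,1]$, and the claim follows. $\square$

## 6. Proofs of Theorem 2 and Corollary 3

**Step 1: integrality.** Let $\bar\lambda_k=\mathbf E\lambda_k$ and $\bar{\mathcal N}(a)=\#\{k:\bar\lambda_k>a\}$. Put
$$r=\theta^{-1}\log(20d),\qquad r'=v\sqrt{2\log(40d^2)} .$$
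Since $f(x)\le e^{\theta x}$ and $1-f(x)\le e^{-\theta x}$,
$$\mathbf 1_{x>r}-\frac1{20d}\le f(x)\le\mathbf 1_{x>-r}+\frac1{20d}.$$
We have $\|Y_0-X_{\rm free}\|\le2\eta$, and the trace of an increasing function is monotone in the operator. Hence
$$\mathcal N(a+r+2\eta)-\tfrac1{20}\le F_0(a)\le\mathcal N(a-r-2\eta)+\tfrac1{20}.$$
By Gaussian concentration, $\max_k|\lambda_k-\bar\lambda_k|\le r'$ outside an event of probability at most $1/(20d)$. Hence
$$\bar{\mathcal N}(a+r+r')-\tfrac1{10}\le F_1(a)\le\bar{\mathcal N}(a-r-r')+\tfrac1{10}.$$
Set $\varepsilon'=Cb+2r+r'+2\eta$. Proposition 8 gives, for all $a$,
$$\bar{\mathcal N}(a+\varepsilon')\le\mathcal N(a)+\tfrac3{20},\qquad\mathcal N(a+\varepsilon')\le\bar{\mathcal N}(a)+\tfrac3{20}.$$

Let $u\in[k-\frac34,k-\frac14]$. The first inequality at $a=\gamma(u)$ shows that the integer $\bar{\mathcal N}(\gamma(u)+\varepsilon')$ is less than $k$. So $\bar\lambda_k\le\gamma(u)+\varepsilon'$. The second at $a=\bar\lambda_k$ gives $\mathcal N(\bar\lambda_k+\varepsilon')\le k-1+\frac3{20}\le u$. So $\gamma(u)\le\bar\lambda_k+\varepsilon'$.

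**Step 2: choice of parameters.** With $\eta=v$ we have $\delta\le2v$, so
$$\varepsilon'\lesssim L/\theta+v\sqrt{\sigma\theta}+v^2\theta+v\sqrt L .$$
Choosing $1/\theta=\max\{v/\sqrt L,(\sigma v^2/L^2)^{1/3}\}$ gives $\varepsilon'\lesssim v\sqrt L+\sigma^{1/3}v^{2/3}L^{1/3}$.

The second entry of the minimum defining $\varepsilon$ is the smaller one only when $\sigma\ge vL^2$. In that case take $\eta=0$ and $1/\theta=(\sigma v^4/L^2)^{1/5}\ge v$. Then
$$\varepsilon'\lesssim L/\theta+v^2\sigma^{1/2}\theta^{3/2}+v^4\theta^3+v\sqrt L\lesssim v\sqrt L+\sigma^{1/5}v^{4/5}L^{3/5}.$$
In all cases,
$$|\bar\lambda_k-\gamma(u)|\le C\varepsilon\quad\text{for }u\in[k-\tfrac34,k-\tfrac14].\tag{22}$$

**Step 3: the remaining quantiles.** Let $p=2^j$ with $j\ge0$, and let $(E_\alpha)$ be an orthonormal basis of the Hermitian $p\times p$ matrices. Then $\sum_\alpha E_\alpha^2=pI$. Consider
$$X^{(p)}=A_0\otimes I_p+p^{-1/2}\sum_{i,\alpha}g_{i\alpha}\,A_i\otimes E_\alpha ,$$
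with independent standard Gaussians $g_{i\alpha}$. It has dimension $dp$ and parameters $\sigma$ and $v/\sqrt p$. Its error parameter is therefore at most $(1+j)2^{-j/3}\varepsilon$.

Its covariance map sends $U\otimes I$ to $S(U)\otimes I$. By (9), its free model has the same spectral distribution $\mu$, so its quantile function is $u\mapsto\gamma(u/p)$.

Apply (22) to $X^{(p)}$ with the indices $p(k-1)+1$ and $pk$. It follows that $\gamma$ oscillates by at most $C(1+j)2^{-j/3}\varepsilon$ on each of the intervals
$$k-1+2^{-j}[\tfrac14,\tfrac34]\qquad\text{and}\qquad k-2^{-j}[\tfrac14,\tfrac34].$$
In each family, consecutive intervals overlap. Together they cover $(k-1,k)$. Summing over $j$ extends (22) to all $u\in(k-1,k)$.

Gaussian concentration gives $\mathbf E\max_k|\lambda_k-\bar\lambda_k|\lesssim v\sqrt L$, so $\mathbf E\mathcal W\le C\varepsilon$. By Weyl's inequality, $\mathcal W$ is a $\sigma_*$-Lipschitz function of $(g_i)$. This gives the tail bound and proves Theorem 2. $\square$

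**Proof of Corollary 3.** Suppose $\mathcal W<\operatorname{dist}(a,\operatorname{sp}X_{\rm free})$. Each $\gamma(u)$ lies in $\operatorname{sp}X_{\rm free}$. So for $u\in(k-1,k)$ we have $\lambda_k>a$ if and only if $\gamma(u)>a$. The set $\{u\in(0,d):\gamma(u)>a\}$ has length $\mathcal N(a)$, which proves the count.

The formula for $\mathcal N(a)$ is the matrix analogue of the residue computation in [13]. It is known [1a], and we include the short proof. Take $Y=X_{\rm free}$. For $\operatorname{Im}z>0$, with principal logarithms,
$$\operatorname{Tr}\tau[\log(X_{\rm free}-z)]=\operatorname{Tr}\log M_z^{-1}+\tfrac12\operatorname{Tr}M_zS(M_z).$$
Indeed, by (10) both sides have derivative $-\operatorname{Tr}M_z$, and their difference vanishes as $z\to i\infty$.

As $z\to a$, the eigenvalues of $M_z^{-1}$ approach, from the lower half-plane, those of the invertible Hermitian matrix $M_a^{-1}=A_0-a-S(M_a)$. Taking imaginary parts shows that this matrix has exactly $d-\mathcal N(a)$ negative eigenvalues. $\square$

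## References

[1a] J. Alt, L. Erdős, T. Krüger, *The Dyson equation with linear self-energy: spectral bands, edges and cusps*, Doc. Math. 25 (2020).

[1b] J. Alt, L. Erdős, T. Krüger, D. Schröder, *Correlated random matrices: band rigidity and edge universality*, Ann. Probab. 48 (2020).

[2] Z. D. Bai, J. W. Silverstein, *Exact separation of eigenvalues of large dimensional sample covariance matrices*, Ann. Probab. 27 (1999).

[3] A. S. Bandeira, M. T. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023), 419–487.

[4] A. S. Bandeira, G. Cipolloni, D. Schröder, R. van Handel, *Matrix concentration inequalities and free probability II. Two-sided bounds and applications*, arXiv:2406.11453.

[5] A. S. Bandeira, D. Kunisky, P. Nizić-Nikolac, L. Pesenti, R. Wang, *Matrix concentration and equivalent operators on Fock spaces*, arXiv:2610.01982.

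[6] M. Capitaine, *Exact separation phenomenon for the eigenvalues of large information-plus-noise type matrices, and an application to spiked models*, Indiana Univ. Math. J. 63 (2014).

[7] B. Collins, A. Guionnet, F. Parraud, *On the operator norm of non-commutative polynomials in deterministic matrices and iid GUE matrices*, Camb. J. Math. 10 (2022).

[8] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).

[9] U. Haagerup, H. Schultz, S. Thorbjørnsen, *A random matrix approach to the lack of projections in $C^*_{\rm red}(\mathbb F_2)$*, Adv. Math. 204 (2006).

[10] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005), 711–775.

[11] T. Kathuria, *A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison–Singer conjecture*, arXiv:2609.18913.

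[12] F. Lehner, *Computing norms of free operators with matrix coefficients*, Amer. J. Math. 121 (1999), 453–486.

[13] P. Loubaton, P. Vallet, *Almost sure localization of the eigenvalues in a Gaussian information plus noise model. Application to the spiked models*, Electron. J. Probab. 16 (2011).

[14] J. A. Tropp, *Second-order matrix concentration inequalities*, Appl. Comput. Harmon. Anal. 44 (2018).

[15] R. Wang, L. C. Lau, H. Zhou, *Derandomizing matrix concentration inequalities from free probability*, arXiv:2601.08111.
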